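# Definable choice and Seese's conjecture for stable graph classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seese conjectured in 1991 that every class of graphs with a decidable monadic second-order (MSO) theory has bounded clique-width. Courcelle and Oum proved the weaker statement in which MSO is extended by a parity predicate. We prove the conjecture itself for every stable class, that is, every class excluding a half graph. For arbitrary classes, we prove that decidability forces linear neighbourhood complexity. Both results rest on a theorem about all finite structures: one fixed MSO formula with two set parameters chooses an element from every nonempty member of any family of sets indexed by elements.

## 1. Introduction

All structures are finite. MSO quantifies over elements and sets of elements. It has no edge-set quantifiers and no cardinality predicates.

**Conjecture (Seese [20]).** A class of graphs with a decidable MSO theory has bounded clique-width.

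The corresponding questions are better understood when cardinality predicates are added. Answering a question of Courcelle (see [7, §7.5]), Bès [1] showed that any cardinality predicate not already MSO-definable on linear orders makes the logic undecidable on finite linear orders. Courcelle and Oum [8] proved the conjecture for MSO with the predicate "$|X|$ is even". What remains is to do without any such predicate.

### Previous results

The conjecture is known for the following classes:

- classes of planar graphs (Seese [20]);
- uniformly sparse classes, and classes of line graphs, interval graphs or two-dimensional partial orders (Courcelle [5, 6]);
- the minimal hereditary classes of unbounded clique-width examined by Dawar and Sankaran [9].

For first-order transductions of classes of bounded expansion, it follows from the sparsification theorem of Dreier, Gajarský and Pilipczuk [10].

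Siebertz [21] recently showed that decompositions of graphs of bounded clique-width are MSO-definable. His Section 10 discusses Seese's conjecture and observes that the open case is that of monadically dependent classes. Dreier, Mählmann, McCarty, Pilipczuk and Toruńczyk [11] proved that these classes have neighbourhood complexity $n^{1+o(1)}$.

### New results

A *ladder of length $t$* in a binary relation $e$ consists of elements $a_1,\dots,a_t,b_1,\dots,b_t$ such that $e(a_i,b_j)$ holds exactly when $i\le j$. We call a graph class *stable* if the ladders in its edge relations have bounded length. Equivalently, it excludes some half graph as a semi-induced subgraph. Such classes are also called edge-stable. They include all monadically stable classes, in particular all first-order transductions of nowhere dense classes.

A class *transduces grids* if a single MSO transduction produces all square grids from it.

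**Theorem 1 (Seese's conjecture for stable classes).** For every $t$ there are an MSO transduction $\tau$ and a function $f$ with the following property. If a graph has no ladder of length $t$ and has clique-width at least $f(n)$, then the $n\times n$ grid is an output of $\tau$ on that graph.

Consequently, the following are equivalent for a stable class $\mathcal C$:

1. $\mathcal C$ has bounded clique-width.
2. $\mathcal C$ is contained in a class with a decidable MSO theory.
3. $\mathcal C$ does not transduce grids.

Corollary 8 extends this to structures with several binary relations. The next theorem needs no stability assumption and allows relations of any arity.

**Theorem 2 (linear neighbourhood complexity).** Let $\mathcal C$ be a class of relational structures that does not transduce grids. For every MSO formula $\varphi(x,y,\bar Z)$ there is a constant $K$ such that, for every structure in $\mathcal C$ with universe $V$, all values of $\bar Z$, and every nonempty $B\subseteq V$,
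$$\bigl|\{\,\{b\in B:\varphi(a,b,\bar Z)\}\;:\;a\in V\,\}\bigr|\le K|B|.$$

Taking $\varphi$ to be adjacency proves Seese's conjecture for every graph class whose neighbourhood complexity is not linear.

The main tool is the following theorem. A *forest order* is a partial order in which the elements below any given element form a chain. For $E\subseteq V\times V$, write $E(a)=\{b:(a,b)\in E\}$.

**Theorem 3 (definable choice).** There is an MSO formula $\lambda(x,y,P,Q)$ with the following property. For every finite set $V$ and every $E\subseteq V\times V$, there are $P,Q\subseteq V$ such that $\lambda$ defines in $(V,E)$ a forest order in which every nonempty set $E(a)$ has a least element.

Theorem 1 follows by iterating Theorem 3. A bounded number of iterations encodes a stable graph in a bipartite graph in which each neighbourhood on one side has a definable linear order. Parity is definable on ordered sets, and this is enough for the linear algebra in the argument of Courcelle and Oum.

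The full conjecture is not proved here. Section 7 describes the remaining case.

## 2. Preliminaries

An *MSO transduction* guesses a fixed number of subsets of its input, called parameters. It then takes a fixed number of copies of the input and defines the universe and relations of the output by MSO formulas. Transductions are closed under composition [7]. Since a transduction can pass to an induced subgraph, producing arbitrarily large square grids suffices for transducing grids.

The *cut-rank* of a vertex set $X$ is the rank over $\mathbb F_2$ of the adjacency matrix between $X$ and its complement. A *rank decomposition* is a tree whose leaves are the vertices and whose inner nodes have degree three. Each tree edge splits the vertices into two sets, and the width is the largest cut-rank of such a set. The *rank-width* is the least width of a rank decomposition.

Let $H$ be a bipartite graph with sides $U,W$ and $W\times U$ adjacency matrix $A$. We write $M(H)$ for the binary matroid on $W\cup U$ represented by $[\,I_W\mid A\,]$.

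We use the following published facts.

**(F1)** A class that transduces grids has an undecidable MSO theory [20, 7].

**(F2)** MSO transductions between graphs preserve bounded clique-width. Every class of bounded clique-width is contained in the image of the class of trees under an MSO transduction. For each $k$, the class of all graphs of clique-width at most $k$ has a decidable MSO theory [7].

**(F3)** A graph class has bounded clique-width if and only if it has bounded rank-width [19].

**(F4)** There is a function $g$ such that, if a bipartite graph $H$ has rank-width at least $g(n)$, then $M(H)$ has a minor isomorphic to the cycle matroid of the $(n+1)\times(n+1)$ grid. This combines the grid theorem for binary matroids [13] with the fact that the branch-width of $M(H)$ is the rank-width of $H$ plus one [18].

We also need the Littlestone dimension, or Shelah 2-rank. View a relation $e\subseteq V\times V$ as a function to $\mathbb F_2$. For $F\subseteq V$, $c\in V$ and $\varepsilon\in\mathbb F_2$, put
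$$F^{c,\varepsilon}=\{a\in F:e(a,c)=\varepsilon\}.$$
Set $\dim\varnothing=-1$ and $\dim F\ge0$ for nonempty $F$. For $r\ge0$, declare $\dim F\ge r+1$ when some $c$ satisfies both $\dim F^{c,0}\ge r$ and $\dim F^{c,1}\ge r$. The dimension is monotone under inclusion. For fixed $r$, the condition $\dim F\ge r$ is first-order expressible in $e$ and $F$.

**(F5)** For every $t$ there is $d$ such that $\dim V\le d$ whenever $e$ has no ladder of length $t$ (Shelah; see [16, Lemma 6.7.9]).

## 3. Definable choice

We construct the order by a depth-first search in which visiting a point claims every unclaimed set containing it. Courcelle [4] used depth-first trees to orient hypergraphs of bounded rank in MSO. Here the sets have unbounded size. The key observation is that the parity of the depths is enough to recover the whole search forest.

**Proof of Theorem 3.** Form the incidence graph of the family. It has a *point* $b$ for every $b\in V$ and a separate *index* $\hat a$ for every $a$ with $E(a)\ne\varnothing$. The neighbours of $\hat a$ are the points of $E(a)$.

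Call a nonempty vertex set $K$ a *piece* if it is connected and $E(a)\subseteq K$ for every index $\hat a\in K$. Every component of the incidence graph is a piece.

*Construction.* We process a piece $K$ together with a chosen point $r\in K$ and a level $i$, as follows.

1. Give level $i$ to $r$ and to every index $\hat a\in K$ adjacent to $r$. For these indices, put $h(a)=r$.
2. Delete $r$ and these indices from $K$.
3. In each component $K'$ of what remains, choose a point $r'$ adjacent to an index deleted in step 2. Make $r'$ a child of $r$, and process $K'$ with point $r'$ and level $i+1$.

To justify step 3, note that the only deleted point is $r$, and no remaining index is adjacent to $r$. Hence $K'$ is a piece. Since $K$ is connected, some edge joins $K'$ to a deleted vertex. That vertex cannot be $r$, so the edge joins a point of $K'$ to a deleted index.

Start in each component of the incidence graph with an arbitrary point and level $0$. The result is a rooted forest on $V$. Write $x\le y$ if $x$ is an ancestor of $y$ or $x=y$.

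When $K$ is processed with point $r$, the points of $K$ are exactly those $b$ with $r\le b$. This gives two properties.

**(a)** For every index $\hat a$, the point $h(a)$ is the least element of $E(a)$. It has the same level as $\hat a$.

**(b)** If $b$ has parent $r$, then some index $\hat a$ satisfies $b\in E(a)$ and $h(a)=r$.

It remains to define $\le$ in MSO.

*The formula.* Let $P$ consist of those $a$ whose index has even level, and let $Q$ consist of the points of even level. Say that $a$ *guards* $b$ if
$$E(a,b)\ \wedge\ (a\in P\leftrightarrow b\notin Q).$$
Call $X\subseteq V$ *$x$-closed* if
$$\forall b\ \Bigl[\bigl(b\ne x\ \wedge\ \forall a\,(a\text{ guards }b\to E(a)\cap X\ne\varnothing)\bigr)\to b\in X\Bigr].$$
Let $\lambda(x,y,P,Q)$ say that some $x$-closed set omits $y$. We claim that
$$X_x=\{b:x\not\le b\}$$
is the least $x$-closed set. The claim implies that $\lambda$ defines $x\le y$.

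First, $X_x$ is $x$-closed. Suppose $b\ne x$ and $b\notin X_x$. Then $x<b$, so $b$ has a parent $r\ge x$. Take $a$ as in (b). The levels of $\hat a$ and $b$ differ by one, so $a$ guards $b$. By (a), every $c\in E(a)$ satisfies $c\ge r\ge x$. Thus $E(a)\cap X_x=\varnothing$, and the closure condition does not require $b\in X_x$.

Second, let $X$ be any $x$-closed set. We prove that every $b\in X_x$ belongs to $X$, by induction on the level of $b$. Certainly $b\ne x$. Suppose $a$ guards $b$. By (a), $h(a)\le b$, and the levels of these two points have different parity. Hence $h(a)<b$. Since $x\not\le b$, also $x\not\le h(a)$, so $h(a)\in X$ by induction. Thus $E(a)$ meets $X$ for every guard $a$ of $b$, and therefore $b\in X$. ∎

**Corollary 4 (Skolem functions).** For every MSO formula $\varphi(x,y_1,\dots,y_k)$, possibly with set parameters, there are $k$ MSO formulas using $2k$ additional set parameters with the following property. In every finite structure, for suitable values of the new parameters, they define functions $f_1,\dots,f_k$ on $\{a:\exists\bar y\,\varphi(a,\bar y)\}$ that satisfy $\varphi(a,f_1(a),\dots,f_k(a))$.

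**Proof.** Given $f_1,\dots,f_{j-1}$, apply Theorem 3 to the definable relation
$$E(a,b)\iff\exists y_{j+1}\cdots\exists y_k\ \varphi(a,f_1(a),\dots,f_{j-1}(a),b,y_{j+1},\dots,y_k).$$
Let $f_j(a)$ be the least element of $E(a)$. ∎

## 4. Locally ordered bipartite graphs

A *locally ordered bipartite graph* is a bipartite graph $H$ with marked sides $U,W$, together with a ternary relation that specifies a linear order $<_w$ on $N(w)$ for each $w\in W$. The orders need not agree with each other, and neighbourhoods of vertices in $U$ carry no order. Its rank-width means that of $H$.

The next proof follows Courcelle and Oum [8] and Hliněný and Seese [15]. The point is that parity is needed only inside the sets $N(w)$.

**Proposition 5.** There is an MSO transduction that produces the $n\times n$ grid from every locally ordered bipartite graph of rank-width at least $g(n)$.

**Proof.** A *cycle* of a binary matroid is a set of elements whose columns sum to zero. Thus $Z\subseteq U\cup W$ is a cycle of $M(H)$ exactly when, for every $w\in W$,
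$$w\in Z\iff |Z\cap N(w)|\text{ is odd}.$$
A nonempty ordered set has odd size exactly when some subset contains its first element, its last element, and exactly one of every two consecutive elements. The orders $<_w$ therefore make "$Z$ is a cycle" MSO-definable.

By (F4), some minor $M(H)/C\setminus D$, with ground set $S$, is isomorphic to the cycle matroid of the $(n+1)\times(n+1)$ grid. Identify $S$ with the edges of that grid, and guess $S$ and $C$ as parameters.

A set $Z\subseteq S$ is a cycle of the minor exactly when $Z\cup C'$ is a cycle of $M(H)$ for some $C'\subseteq C$. So the cycles of the minor are definable. Its four-element cycles are precisely the boundaries of the unit squares.

Guess three more sets $S_0,S_1,S_2$, where $S_i$ consists of the horizontal edges at heights congruent to $i$ modulo $3$. The bottom edge of a unit square is its unique edge lying in some $S_i$ for which the square also has an edge in $S_{i+1}$, with subscripts taken modulo $3$.

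Output the bottom edges of the squares. Make two of them adjacent if their squares are distinct and share an edge. This graph is the $n\times n$ grid, and the formulas do not depend on $n$. ∎

## 5. Stable relations

**Proposition 6.** For every $d$ there are MSO transductions $\mathrm{Enc}_d$ and $\mathrm{Dec}_d$ with the following property. If $e\subseteq V\times V$ and $0\le\dim V\le d$, then some output of $\mathrm{Enc}_d$ on $(V,e)$ is a locally ordered bipartite graph $H$ from which $\mathrm{Dec}_d$ produces $(V,e)$. The decoder uses only the underlying graph of $H$.

**Proof.** We first write $e$ as a sum of corrections along a tree of bounded height. We then show that the corrections belonging to any one column are definably ordered.

*Step 1: default values.* For nonempty $F\subseteq V$ and $c\in V$, at most one of $F^{c,0}$ and $F^{c,1}$ has dimension $\dim F$. Define
$$\delta(F,c)=\begin{cases}1&\text{if }\dim F^{c,1}=\dim F,\\0&\text{otherwise,}\end{cases}
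\qquad
X(F,c)=\{a\in F:e(a,c)\ne\delta(F,c)\}.$$
In either case,
$$\dim X(F,c)<\dim F.\tag{1}$$
In particular $X(F,c)\ne F$, so
$$\text{some }a\in F\text{ satisfies }e(a,c)=\delta(F,c).\tag{2}$$
All dimensions are at most $d$. Hence $\delta(F,c)$ and $X(F,c)$ are definable by formulas depending only on $d$.

*Step 2: a tree of sets.* We construct families $\mathcal P_0,\mathcal P_1,\dots$, each consisting of disjoint nonempty sets. Start with $\mathcal P_0=\{V\}$.

Given $\mathcal P_i$, define
$$E_i(a)=\{c:a\in X(F,c)\}\qquad\text{for }a\in F\in\mathcal P_i,$$
and put $E_i(a)=\varnothing$ for all other $a$. Apply Theorem 3 to $E_i$, obtaining a forest order $\le_i$ on $V$. When $E_i(a)$ is nonempty, let $h_i(a)$ be its least element.

The *children* of $F\in\mathcal P_i$ are the nonempty sets
$$F'=\{a\in F:E_i(a)\ne\varnothing,\ h_i(a)=b\},\qquad b\in V.$$
Call $b$ the *label* of $F'$. Distinct children of $F$ have distinct labels. Let $\mathcal P_{i+1}$ consist of all children of members of $\mathcal P_i$.

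A child with label $b$ is contained in $X(F,b)$. By (1), it has smaller dimension than its parent. Thus $\mathcal P_{d+1}$ is empty, and the constructed sets are the nodes of a rooted tree $T$ of height at most $d$.

The nodes containing an element $a$ form a path from the root to a last node $F_a$. If $F_a\in\mathcal P_i$, then $E_i(a)=\varnothing$, since otherwise $a$ would belong to a child. Therefore
$$e(a,c)=\delta(F_a,c)\qquad\text{for every }c.$$

Define corrections in $\mathbb F_2$ by $\Delta(V,c)=\delta(V,c)$ and, for a child $F'$ of $F$,
$$\Delta(F',c)=\delta(F',c)+\delta(F,c).$$
Summing along the path to $F_a$ gives
$$e(a,c)=\sum_{F\in T,\ a\in F}\Delta(F,c).\tag{3}$$

*Step 3: ordering the corrections.* Fix $c$. Call the root *active*, and call a child $F'$ of $F$ active if it meets $X(F,c)$. We verify three facts.

**(i) Every node with nonzero correction at $c$ is active.** This holds for the root by definition. Suppose $F'$ is a child of $F$ and $\Delta(F',c)=1$. By (2), some $a\in F'$ satisfies
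$$e(a,c)=\delta(F',c)\ne\delta(F,c).$$
Hence $a\in X(F,c)$.

**(ii) The parent of an active node is active.** If $F$ has an active child, then $X(F,c)$ is nonempty. Together with (2), this shows that $e(\cdot,c)$ takes both values on $F$. If $F$ has a parent $F^-$, one of these values differs from $\delta(F^-,c)$. So $F$ meets $X(F^-,c)$.

**(iii) The labels of the active children of $F\in\mathcal P_i$ form a chain in $\le_i$.** Let $F'$ be an active child with label $b$, and take $a\in F'\cap X(F,c)$. Then $c\in E_i(a)$, so
$$b=h_i(a)\le_i c.$$
In a forest order, the elements below $c$ form a chain.

By (ii), the active nodes form a rooted subtree. By (iii), the siblings in this subtree are linearly ordered by their labels. Let $<_c$ be its preorder traversal order. Thus ancestors come first, and two incomparable nodes are compared using the children of their last common ancestor. By (i), $<_c$ linearly orders
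$$\{F\in T:\Delta(F,c)=1\}.$$

*Step 4: the bipartite graph.* The side $U$ of $H$ consists of the nodes of $T$ and a vertex $u_a$ for each $a\in V$. The side $W$ has three kinds of vertices:

| Vertex of $W$ | Neighbourhood, in order |
|---|---|
| $t_F$, for each nonroot node $F$ | the parent of $F$, then $F$ |
| $p_a$, for each $a\in V$ | $u_a$, then $F_a$ |
| $q_c$, for each $c\in V$ | $u_c$, then the nodes with $\Delta(F,c)=1$ in the order $<_c$ |

This is a locally ordered bipartite graph.

*Step 5: the transductions.* By induction on $i$, the relation of lying in the same member of $\mathcal P_i$ is MSO-definable, as are $E_i$, $\le_i$ and $h_i$. Each level uses two new set parameters, and there are at most $d+1$ levels.

For each level, guess one further set containing exactly one element of each member of $\mathcal P_i$. Use copies of these representatives for the vertices $F$ and $t_F$. Use three more copies of $V$ for the vertices $u_a$, $p_a$ and $q_a$. The adjacencies and orders in the table are then definable. This gives $\mathrm{Enc}_d$.

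The decoder guesses the kind of each vertex and the level of each node. The vertices $t_F$ let it recover $T$. Given $u_a$ and $u_c$, it finds $F_a$ through $p_a$, and finds $q_c$ next to $u_c$. By (3), $e(a,c)$ is the parity of the number of neighbours of $q_c$ on the path from the root to $F_a$. That path has at most $d+1$ nodes, so this parity is first-order expressible. This gives $\mathrm{Dec}_d$. ∎

For later use, we record that the decoder also controls clique-width.

**Lemma 7.** For all $d,w$ there is $k$ such that, whenever a graph $G$ is encoded by $H$ as in Proposition 6 and $H$ has rank-width less than $w$, the graph $G$ has clique-width less than $k$.

**Proof.** By (F3), the graphs of rank-width less than $w$ have bounded clique-width. By (F2), so do the graphs that $\mathrm{Dec}_d$ produces from them. ∎

**Proof of Theorem 1.** Choose $d$ from $t$ by (F5). Let $f(n)$ be the number supplied by Lemma 7 for $w=g(n)$.

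Suppose $G$ has no ladder of length $t$ and has clique-width at least $f(n)$. Its encoding $H$ then has rank-width at least $g(n)$. Composing $\mathrm{Enc}_d$ with the transduction of Proposition 5 produces the $n\times n$ grid. This proves the first assertion, and hence the implication $3\Rightarrow1$.

The implication $1\Rightarrow2$ is part of (F2). The implication $2\Rightarrow3$ follows from (F1), since any class containing a class that transduces grids also transduces grids. ∎

The same proof gives Seese's formulation in terms of trees for binary structures. Forest orders may be included, although they need not be stable.

**Corollary 8.** Let $\mathcal C$ be a class of structures with finitely many unary and binary relation symbols. Suppose that each binary symbol either has ladders of bounded length throughout $\mathcal C$ or is always interpreted as a forest order. Then $\mathcal C$ transduces grids or is contained in the image of the class of trees under an MSO transduction.

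**Proof.** Encode each relation with bounded ladders by Proposition 6.

For a forest order $\le$, introduce vertices $u_a,z_a\in U$ and $p_a,q_a\in W$ for each element $a$. Put
$$N(p_a)=\{u_a,z_a\},\qquad N(q_c)=\{u_c\}\cup\{z_a:a\le c\}.$$
These neighbourhoods are definably ordered, and the order $\le$ can be recovered from the graph once the four kinds of vertices are marked.

Glue all the encodings along the vertices $u_a$. We obtain a transduction to locally ordered bipartite graphs, with a decoder that uses only their underlying graphs and guesses the unary relations.

If these encodings have unbounded rank-width, Proposition 5 applies. Otherwise (F3) and (F2) produce their underlying graphs from trees, and we compose with the decoder. ∎

## 6. Linear neighbourhood complexity

To prove Theorem 2, we name each neighbourhood by a bounded tuple and select the names by Corollary 4.

Let $\mathcal F\subseteq2^B$. Call $S\in\mathcal F$ *$k$-isolated* if there is a set of at most $k$ points on which no other member of $\mathcal F$ agrees with $S$. Chen, Cheng and Tang [3] proved that, for every $v$, there is $k_0$ such that every nonempty finite family of VC-dimension at most $v$ has a $k_0$-isolated member.

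The following known consequence uses the argument of Moran and Yehudayoff [17], as adapted by Eshel and Kaplan [12]. We include the proof for completeness.

**Lemma 9.** For every $v$ there are $k,m\ge1$ with the following property. If $B$ is finite and nonempty and $\mathcal F\subseteq2^B$ has VC-dimension at most $v$, then every $S\in\mathcal F$ is the pointwise strict majority of a sequence of $m$ members of $\mathcal F$, each $k$-isolated.

**Proof.** Fix $S$, and let $\mu$ be a probability measure on $B$. The family $\{S\triangle S':S'\in\mathcal F\}$ has VC-dimension at most $v$. By the $\varepsilon$-net theorem [14], there is $N\subseteq B$, of size at most some $s=s(v)$, such that every $S'\in\mathcal F$ agreeing with $S$ on $N$ satisfies
$$\mu(S\triangle S')\le1/3.$$
The subfamily agreeing with $S$ on $N$ has a $k_0$-isolated member. That member is $k$-isolated in $\mathcal F$, where $k=s+k_0$.

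Since $\mu$ was arbitrary, the minimax theorem gives a probability distribution on the $k$-isolated members $S'$ such that
$$\Pr[b\in S\triangle S']\le1/3\qquad\text{for every }b\in B.$$
The events $\{S':b\in S'\}$ form a family of VC-dimension less than $2^{v+1}$, by the standard bound on dual VC-dimension. By the approximation theorem of Vapnik and Chervonenkis [22], some sample of size $m=m(v)$ approximates all their probabilities within $1/8$. At every point, the fraction of this sample that disagrees with $S$ is at most $1/3+1/8<1/2$. ∎

**Lemma 10.** Let a graph have rank-width at most $w$, and let $B$ be a set of at least two vertices. The vertices outside $B$ have at most $2\cdot4^w|B|$ distinct neighbourhoods in $B$.

**Proof.** Take a rank decomposition of width at most $w$ and its minimal subtree containing $B$. Splitting this subtree at its nodes of degree three gives $2|B|-3$ paths. Every leaf outside $B$ lies in a branch attached to an interior node of one of these paths.

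Let $X$ be the set of leaves attached in this way to one path. Its complement is the union of two sets cut off by the first and last edges of the path. Hence $X$ has cut-rank at most $2w$. Its vertices therefore have at most $4^w$ distinct neighbourhoods outside $X$, and in particular in $B$. ∎

**Proof of Theorem 2.** Write $E(a)=\{b:\varphi(a,b,\bar Z)\}$.

The families $\{E(a):a\in V\}$ have uniformly bounded VC-dimension. Otherwise they shatter arbitrarily large sets. Taking two copies of the universe and restricting to suitable subsets would then transduce every bipartite graph in which the vertices on one side have distinct neighbourhoods. These include all sufficiently large square grids.

Let $k,m$ be given by Lemma 9 for this bound, and put $\ell=km$. Fix a structure, values of $\bar Z$, and $B$. We may assume $|B|\ge2$. Let
$$\mathcal F=\{E(a)\cap B:a\in V\},$$
and choose a set $A\subseteq V$ containing one representative of each member of $\mathcal F$.

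A *name* for $a\in A$ is an array of points $b_{ij}\in B$ and bits $\varepsilon_{ij}$, for $1\le i\le m$ and $1\le j\le k$, satisfying two conditions:

- For each $i$, exactly one $S_i\in\mathcal F$ satisfies $b_{ij}\in S_i\iff\varepsilon_{ij}=1$ for all $j$.
- The set $E(a)\cap B$ is the pointwise strict majority of $S_1,\dots,S_m$.

Every $a\in A$ has a name, by Lemma 9 and padding the isolating sets to length $k$. Distinct elements of $A$ have no name in common.

For each $a$, fix the bits of one name, and store these bits in $\ell$ set parameters. With $A$ and $B$ as further parameters, the statement that $(b_{ij})$ completes the stored bits to a name for $a$ is MSO-definable. Corollary 4 therefore supplies definable functions
$$f_1,\dots,f_\ell:A\to B$$
that select such a completion.

Form a bipartite graph $H$ on disjoint copies of $A$ and $B$ by joining $a$ to $f_1(a),\dots,f_\ell(a)$. Order $N(a)$ by first occurrence in this list. This is a locally ordered bipartite graph, produced by a transduction independent of the structure, of $\bar Z$ and of $B$.

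Since $\mathcal C$ does not transduce grids, Proposition 5 gives a uniform bound $w$ on the rank-width of these graphs. By Lemma 10, the vertices of $A$ have at most $2\cdot4^w|B|$ distinct neighbourhoods in $H$.

Each neighbourhood has at most $\ell$ points, so at most $(2\ell)^\ell$ names use only its points. It follows that
$$|\mathcal F|=|A|\le2\cdot4^w(2\ell)^\ell\,|B|.\qquad∎$$

## 7. The remaining case

Let $\mathcal C$ be a counterexample to Seese's conjecture. By Theorems 1 and 2 and closure of transductions under composition, it must have all of the following properties:

- It contains arbitrarily large half graphs.
- Every stable graph class obtained from it by an MSO transduction has bounded clique-width.
- Every graph class obtained from it by an MSO transduction has linear neighbourhood complexity.

The tree in Section 5, identity (3) and the local orders exist for every finite graph. Stability is used only to make the construction uniformly definable, by bounding both the dimensions and the height of the tree. Campbell and Köhler [2] show how to handle trees of unbounded height without counting when the laminar family is already given. In our construction the family depends on new parameters at every level, and we do not know how to define it with boundedly many parameters in the unstable case.

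## References

1. A. Bès, Expansions of MSO by cardinality relations, *Log. Methods Comput. Sci.* 9(4:18), 2013.
2. R. Campbell, N. Köhler, The role of counting quantifiers in laminar set systems, arXiv:2512.02617.
3. X. Chen, Y. Cheng, B. Tang, On the recursive teaching dimension of VC classes, *NIPS* 2016.
4. B. Courcelle, The monadic second-order logic of graphs VIII: Orientations, *Ann. Pure Appl. Logic* 72, 1995.
5. B. Courcelle, The monadic second-order logic of graphs XIV: Uniformly sparse graphs and edge set quantifications, *Theoret. Comput. Sci.* 299, 2003.
6. B. Courcelle, The monadic second-order logic of graphs XV: On a conjecture by D. Seese, *J. Appl. Logic* 4, 2006.
7. B. Courcelle, J. Engelfriet, *Graph Structure and Monadic Second-Order Logic*, Cambridge University Press, 2012.
8. B. Courcelle, S. Oum, Vertex-minors, monadic second-order logic, and a conjecture by Seese, *J. Combin. Theory Ser. B* 97, 2007.
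9. A. Dawar, A. Sankaran, MSO undecidability for hereditary classes of unbounded clique width, *CSL* 2022.
10. J. Dreier, J. Gajarský, M. Pilipczuk, Efficient reversal of transductions of sparse graph classes, arXiv:2601.14906.
11. J. Dreier, N. Mählmann, R. McCarty, M. Pilipczuk, S. Toruńczyk, Neighborhood complexity and radius-1 merge-width in monadically dependent graph classes, arXiv:2607.10941.
12. S. Eshel, I. Kaplan, On uniform definability of types over finite sets for NIP formulas, *J. Math. Log.* 21, 2021.
13. J. Geelen, B. Gerards, G. Whittle, Excluding a planar graph from GF(q)-representable matroids, *J. Combin. Theory Ser. B* 97, 2007.
14. D. Haussler, E. Welzl, ε-nets and simplex range queries, *Discrete Comput. Geom.* 2, 1987.
15. P. Hliněný, D. Seese, Trees, grids, and MSO decidability: From graphs to matroids, *Theoret. Comput. Sci.* 351, 2006.
16. W. Hodges, *Model Theory*, Cambridge University Press, 1993.
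17. S. Moran, A. Yehudayoff, Sample compression schemes for VC classes, *J. ACM* 63, 2016.
18. S. Oum, Rank-width and vertex-minors, *J. Combin. Theory Ser. B* 95, 2005.
19. S. Oum, P. Seymour, Approximating clique-width and branch-width, *J. Combin. Theory Ser. B* 96, 2006.
20. D. Seese, The structure of the models of decidable monadic theories of graphs, *Ann. Pure Appl. Logic* 53, 1991.
21. S. Siebertz, Definable decompositions for graphs of bounded cliquewidth, arXiv:2611.36387.
22. V. Vapnik, A. Chervonenkis, On the uniform convergence of relative frequencies of events to their probabilities, *Theory Probab. Appl.* 16, 1971.
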